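\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newcommand{\ep}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cD}{\mathcal D}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cN}{\mathcal N}
\newcommand{\fp}{\operatorname{f.p.}}

\begin{document}
\title[Stable vortex tori of large charge]{Stable Vortex Tori of Arbitrarily
Large Charge in the Three-Dimensional Cubic--Quintic Schr\"odinger Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the cubic--quintic Schr\"odinger equation on $\R^3$ has linearly
stable vortex solitons of every sufficiently large topological charge $m$.
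Numerical studies had found stable vortex tori of this equation only at charge
one. The result holds for a general class of competing nonlinearities, which
includes the cubic--quartic model of quantum droplets, and no symmetry is
imposed on the perturbation. The solitons have mass of order $m^6$ and resemble
a ball of fluid pierced by a narrow channel. Their linearized flow is bounded
in $H^1$ on a complement of the eight modes generated by the symmetries. The
proof reduces the second variation of the energy to that of a toroidal
capillary drop with circulation, and controls the displacement of the channel
by passing to a slowly rotating frame. The cubic--quintic solitons are also
nonlinearly orbitally stable under perturbations with any nontrivial discrete
rotational symmetry about their axis.
\end{abstract}
\maketitle

\section{Introduction}
A medium that focuses weak waves and defocuses strong ones can hold a wave
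packet together without an external trap. Light bullets in cubic--quintic
media and quantum droplets in Bose mixtures are the standard examples. They are
modeled by
\begin{equation}\label{NLS}
i\p_t\Psi+\Delta\Psi+g(|\Psi|)\Psi=0,\qquad x\in\R^3,
\end{equation}
where $g\in C^\infty([0,\infty))$ is real and $g(0)=0$. We express the
competition by assuming that there are $\omega_*,f_*>0$ for which
$W(f):=\int_0^f(\omega_*-g(|s|))s\dd s$ satisfies
\begin{equation}\label{W}
W>0\ \text{ on }(0,f_*),\qquad W(f_*)=W'(f_*)=0,\qquad W''(f_*)>0 .
\end{equation}
For the cubic--quintic law $g=s^2-s^4$ this holds with $\omega_*=3/16$, and for
the cubic--quartic law $g=s^2-s^3$ with $\omega_*=25/216$. We rescale the
amplitude so that $f_*=1$.

A \emph{vortex torus} of charge $m\in\mathbb N$ is a finite energy solution
$\Psi=e^{i\omega t+im\theta}F(r,z)$, in cylindrical coordinates, with $F>0$ off
the axis. Such solutions can be found variationally, see \cite{BB}. That
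approach fixes the angular dependence, and so does not address the azimuthal
perturbations which usually break a vortex into fragments; for pure powers in
the plane see \cite{Mz}. Competing nonlinearities can prevent the breakup. In
the plane, the computations of Pego and Warchall \cite{PW} indicate that stable
vortices exist at every charge, see also \cite{DY}. The evidence in three
dimensions is different. Mihalache et al.\ \cite{Mi} found stable
cubic--quintic tori of charge one, and none of higher charge. The first stable
self-trapped states of charge two were computed by Kartashov, Malomed, Tarruell
and Torner \cite{K} in a two-component droplet model. An energy heuristic
\cite{Li} suggests a threshold mass that grows steeply with the charge, and the
review \cite{Luo} leaves open whether stable tori with $m\ge3$ exist.

We show that the charge of a linearly stable vortex torus can be arbitrarily
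large. Let $q$ be the decreasing front, and $c_0$ its tension,
\[
q''=W'(q),\quad q(-\infty)=1,\quad q(0)=\tfrac12,\quad q(\infty)=0,
\qquad c_0:=\int_\R (q')^2 .
\]
Our main result, Theorem \ref{main}, states that \emph{for each small
$\kappa>0$ and every $m\ge m_0(\kappa)$, equation \eqref{NLS} has a linearly
stable vortex torus of charge $m$ and frequency
$\omega=\omega_*-4c_0^2\kappa/m^2$.} The threshold $m_0$ is not explicit, and
we do not decide the charges below it. Nonlinear stability is proved only in
symmetry classes, Corollary \ref{orb}. For general perturbations one expects a
slow radiative instability, of the kind analyzed in the plane by Cuccagna and
Maeda \cite{CM}.

The large charge limit is a thin interface limit. Set
\begin{equation}\label{scale}
\ep:=2c_0/m^2,\qquad \Psi(x,t)=e^{i\omega t}U(\ep x,\ep^2t),\qquad
\omega=\omega_*-\kappa m^2\ep^2 .
\end{equation}
Then $U=\Phi:=e^{im\theta}f(r,z)$ is stationary precisely when
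\begin{equation}\label{prof}
\mathrm E(f):=-\ep^2\Delta f+W'(f)+2c_0\ep\,(r^{-2}-\kappa)f=0 .
\end{equation}
Suppose that $f$ falls from $1$ to $0$ across the boundary $\Sigma$ of a solid
torus $D$. At leading order the energy associated with \eqref{prof} is a
multiple of $|\Sigma|+\int_D(r^{-2}-\kappa)$. This is the energy of a capillary
drop that carries a potential vortex. Its critical points satisfy
\begin{equation}\label{YL}
H+r^{-2}=\kappa\quad\text{on }\Sigma,
\end{equation}
where $H$ is the divergence of the outer normal. For small $\kappa$ we
construct a solution close to a sphere of radius $R\approx2/\kappa$, pierced by
a channel of radius close to one.

Writing $U=\Phi+v$ with $v=e^{im\theta}(a+ib)$ gives the linearized flow
\begin{equation}\label{lin}
\p_ta=L_-b-2mr^{-2}\p_\theta a,\qquad \p_tb=-L_+a-2mr^{-2}\p_\theta b,
\end{equation}
in which
\begin{align*}
L_+&:=-\Delta+m^2(r^{-2}-\kappa)+\ep^{-2}W''(f),\\
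L_-&:=-\Delta+m^2(r^{-2}-\kappa)+\ep^{-2}(\omega_*-g(|f|)).
\end{align*}
The flow preserves the angular wave number $k\ge0$ of $(a,b)$, and there are
three cases. For $k=0$ the mass constraint removes the one direction of
negative energy. For $k\ge2$ the circulation tends to split the channel, but
surface tension is stronger, both along the channel and in the funnels where it
meets the outer surface. The delicate case is $k=1$. Moving the channel off the
axis lowers the energy at a rate of order $R^{-2}$, up to logarithms. A frame
rotating with scaled angular velocity $\sigma$ compensates for this loss, and
it leaves the capillary waves of the outer surface with positive energy if
$\sigma\ll R^{-3/2}$. We prove that $\sigma=R^{-9/5}$ meets both requirements.

There are thus two small parameters. The parameter $\kappa$ is chosen first,
small enough for Sections \ref{s:tori} and \ref{s:pos}, which do not involve
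$W$. It is then fixed, and $\ep$ is taken small in terms of $\kappa$ and $W$.

Several tools come from earlier work. The layer expansion follows
\cite{dMS,ABC}, and equilibria near nondegenerate interfaces were constructed
for the Allen--Cahn equation in \cite{PR}. The splitting into slow interfacial
modes and a coercive remainder goes back to \cite{dMS,C}. As in the bilayer
analysis of Chen and Promislow \cite{CP}, we use slow modes that include
corrections to the leading profile, so that their coupling to the remainder is
of lower order. The quadrature for \eqref{YL} is analogous to that for rigidly
rotating drops \cite{G}. The passage from coercivity to stability is the
energy--momentum method \cite{We,GSS}. The main new step is the positivity of
the reduced forms.

Section \ref{s:tori} constructs the limiting tori and introduces the reduced
forms, whose positivity is proved in Section \ref{s:pos}. In Section
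\ref{s:prof} we solve \eqref{prof} and transfer the positivity to small $\ep$.
Section \ref{s:stab} states and proves the stability theorem. Two technical
proofs are deferred to the Appendix.

\subsection{Notation}
\begin{enumerate}
\item We write $A\lesssim B$ for $A\le CB$, and $A\sim B$ for
$A\lesssim B\lesssim A$. In Sections \ref{s:tori} and \ref{s:pos} the positive
constants $c,C$ are absolute and $o(1)$ refers to $\kappa\to0$. In Section
\ref{s:prof} they may depend on $\kappa$ and $W$, but not on $m$ or $k$, and
$o(1)$ refers to $m\to\infty$.
\item Axisymmetric functions are regarded as functions of $(r,z)$. Their norm
$\|\cdot\|$ and inner product $\langle\cdot,\cdot\rangle$ are those of
$L^2(r\dd r\dd z)$. On a meridian curve with arclength $s$ we use
$L^2(r\dd s)$.
\item The words even and odd refer to the reflection $z\mapsto-z$.
\end{enumerate}

\section{Toroidal interfaces and reduced forms}\label{s:tori}
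Let $(\nu,n)$ be the $(r,z)$ components of the outer normal of a surface of
revolution. Where $r$ is a local coordinate the principal curvatures are
$\nu'$ and $\nu/r$, with $'=\mathrm d/\mathrm dr$, and \eqref{YL} reads
$(r\nu)'=\kappa r-r^{-1}$. Let $\alpha_*\in(1-\kappa,1)$ solve
$\kappa\alpha_*^2+\alpha_*=1$. For $\alpha\in(\alpha_*,1]$ put
$\delta:=\kappa\alpha^2+\alpha-1\in(0,\kappa]$. The solution with
$\nu(\alpha)=-1$ satisfies
\begin{equation}\label{nu}
r\nu=\frac\kappa2(r^2-\alpha^2)-\alpha-\log\frac r\alpha,\qquad
r^2\nu'=\delta+\frac\kappa2(r^2-\alpha^2)+\log\frac r\alpha .
\end{equation}
Hence $\nu$ increases and reaches $1$ at a unique radius $R$. On $[\alpha,R]$
set $n=\sqrt{1-\nu^2}$. The following facts are read off from \eqref{nu}, and
hold uniformly in $\alpha$ as $\kappa\to0$.
\begin{enumerate}
\item[(G1)] $\nu\le\kappa r/2$, $\ \kappa R\to2$, and $\nu(Rx)\to x$ in
$C^\infty_{\rm loc}((0,1])$.
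\item[(G2)] On $[\alpha,3]$ we have $\nu\le-\frac12$ and
$n^2\sim(r-\alpha)(\delta+r-\alpha)$.
\item[(G3)] On $[2,R/2]$ we have $n\ge c$. Where $\nu<0$ we have
$|\nu|\lesssim r^{-1}\log R$.
\item[(G4)] On $[3,\sqrt R]$ we have $-r\nu\ge\frac12\log r$, and both $-r\nu$
and $r^2\nu'$ equal $\log r+O(1)$.
\end{enumerate}

\begin{lemma}\label{torus}
For small $\kappa$ there is an $\alpha\in(\alpha_*,1)$ for which the graph
\[
\Gamma^+:\quad z=-\int_\alpha^r\frac\nu n\dd r,\qquad \alpha\le r\le R,
\]
and its reflection form a smooth, closed, strictly convex curve $\Gamma$. The
torus $\Sigma$ generated by $\Gamma$ solves \eqref{YL}. The arc
$\Gamma^+\cap\{r\le3\}$ has height $(1+o(1))R$, while the arc
$\Gamma^+\cap\{r\ge3,\ \nu<0\}$ has height $O(\log^2R)$.
\end{lemma}
\begin{proof}
The curve closes if $\int_\alpha^R\nu/n\dd r=0$, and this integral is
continuous in $\alpha$. By (G1) the set $\{\nu>0\}$ contributes $(1+o(1))R$.
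By (G3) the set $\{r\ge3,\nu<0\}$ contributes $O(\log^2R)$. By (G2) the
interval $[\alpha,3]$ contributes a negative amount comparable to
$\log(1/\delta)$. The integral is therefore positive at $\alpha=1$, where
$\delta=\kappa$, and tends to $-\infty$ as $\alpha\downarrow\alpha_*$. At a zero
the same three estimates give the stated heights. Since $\nu'>0$ on
$[\alpha,R]$, the normal angle $\vartheta$, with $\nu=\cos\vartheta$, is a
smooth regular parameter on $\Gamma$.
\end{proof}

We fix this curve, and denote by $\cO$ the planar region that it encloses. The
solid generated by $\cO$ is $D$. The set $\cO$ is convex, and its diameter and
inradius are both comparable to $R$. On $\Gamma^+$ we orient arclength so that
$\p_s=n\p_r$; note that $|\mathrm dz|=|\nu|\dd s$. The linearization of
$H+r^{-2}$ with respect to axisymmetric normal displacements is
\[
\cJ:=-r^{-1}\p_s\,r\p_s+V,\qquad V:=-(\nu')^2-\frac{\nu^2}{r^2}-\frac{2\nu}{r^3}.
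\]
From $nn'=-\nu\nu'$ and $(r\nu')'=\nu/r+2/r^2$ we obtain
\begin{equation}\label{jac}
\cJ n=0,\qquad(\cJ+r^{-2})\nu=-2r^{-3}.
\end{equation}

\begin{defn}[Reduced forms]
For $\eta\in H^1(\Gamma)$, $\psi\in H^1(\cO)$, $k\ge0$ and $\sigma\in\R$, let
\begin{align*}
J_k(\eta)&:=\int_\Gamma\Big(\eta_s^2+\big(V+k^2r^{-2}\big)\eta^2\Big)r\dd s,\\
\cD_k(\psi)&:=\iint_\cO\big(|\nabla\psi|^2+k^2r^{-2}\psi^2\big)r\dd r\dd z,\\
\cQ_k^\sigma(\eta,\psi)&:=J_k(\eta)+2\cD_k(\psi)
-4k\int_\Gamma(r^{-2}-\sigma)\eta\psi\,r\dd s .
\end{align*}
\end{defn}
Here $\eta$ represents the displacement of the interface, and $\psi$ the
perturbation of the phase. We need two trace inequalities with constants
independent of $\kappa$. They are proved in the Appendix.

\begin{lemma}\label{trace}
Let $\psi,\chi\in H^1(\cO)$, and let $\chi_0$ be the mean of $\chi$ over
$\Gamma^+\cap\{2\le r\le3\}$. Then
\begin{equation}\label{tr}
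\int_\Gamma\psi^2\dd s\lesssim\cD_1(\psi),\qquad
\int_{\Gamma^+\cap\{r\ge2\}}\frac{(\chi-\chi_0)^2}{r^2}\dd s\lesssim
\iint_\cO\frac{|\nabla\chi|^2}r\dd r\dd z .
\end{equation}
\end{lemma}

\section{Positivity of the reduced forms}\label{s:pos}
Throughout this section $\kappa$ is sufficiently small.

\subsection{Axisymmetric modes}
\begin{prop}\label{k0}
The operator $\cJ$ is invertible on even functions. Moreover $J_0(\eta)>0$ for
all $\eta\ne0$ with $\langle\eta,1\rangle=\langle\eta,z\rangle=0$.
\end{prop}
\begin{proof}
The even and odd parts decouple. By \eqref{jac}, the positive function $n$ is
the Dirichlet ground state of $\cJ$ on $\Gamma^+$. Hence $J_0\ge0$ on odd
functions, with equality only for multiples of $n$, and
$\langle n,z\rangle\neq0$.

In the even case it suffices to consider smooth $\eta$, since a constrained
minimizer of $J_0/\|\eta\|^2$ is smooth. Such an $\eta$ is a smooth function of
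$\cos\vartheta$, and so of $r\in[\alpha,R]$. The same is true of
\[
u:=rn^3(\eta/n)'=r(n^2\eta'+\nu\nu'\eta),
\]
and \eqref{jac} gives $\cJ\eta=-u'/r$. On $C^\infty([\alpha,R])$ define
\[
[u_1,u_2]:=\fp\int_\alpha^R\frac{u_1u_2}{rn^3}\dd r ,
\]
where $\fp$ is Hadamard's finite part. If $h$ is smooth then $h/n$ expands in
half-integer powers at both endpoints, so that $\fp\int(h/n)'\dd r=0$.
Integration by parts therefore yields
\begin{equation}\label{br}
[u,1]=0,\qquad[u,r^2]=-\langle\eta,1\rangle,\qquad[u,u]=\tfrac12J_0(\eta).
\end{equation}

We claim that $[\cdot,\cdot]$ is negative definite on
$P:=\operatorname{span}\{1,r^2\}$. Put $p_1=r^2-\alpha^2$. On $[\alpha,3]$ set
$r=\alpha+\delta y$. By \eqref{nu}, $\delta^{-2}n^2\to2y+y^2$ in
$C^\infty_{\rm loc}([0,\infty))$, while (G2) dominates the tail. Thus
\[
\delta^2\fp\int_\alpha^3\frac{\mathrm dr}{rn^3}\longrightarrow
\fp\int_0^\infty(2y+y^2)^{-3/2}\dd y=-1 .
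\]
By (G2) the same interval contributes $O(\delta^{-1})$ to $[1,p_1]$, and at most
$C\int_\alpha^3\mathrm dr/n\lesssim R$ to $[p_1,p_1]$. By (G1) and (G3) the
interval $[3,R]$ contributes $O(\log R)$ to $[1,1]$ and $O(R^2)$ to $[1,p_1]$.
Its contribution to $R^{-4}[p_1,p_1]$ tends to
$\fp\int_0^1x^3(1-x^2)^{-3/2}\dd x=-2$. As $\delta\lesssim R^{-1}$, we find
\[
[1,1]=-(1+o(1))\delta^{-2},\quad[p_1,p_1]=-(2+o(1))R^4,\quad
[1,p_1]=o(\delta^{-1}R^2),
\]
which proves the claim.

Suppose that $\langle\eta,1\rangle=0$, and choose $p\in P$ equal to $u$ at
$\alpha$ and at $R$. By \eqref{br} we have $[u,p]=0$, and hence
\[
\tfrac12J_0(\eta)=[u-p,u-p]-[p,p].
\]
The first term is a convergent integral of a nonnegative function. So
$J_0(\eta)>0$ unless $u=0$. In that case $\eta$ is a multiple of $n$ on
$\Gamma^+$, and smoothness in $r$ forces $\eta=0$. Finally, if $\eta$ is even and
$\cJ\eta=0$, then $u$ is constant. Since $[u,1]=0\ne[1,1]$, again $u=0$.
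\end{proof}

\subsection{Splitting modes}
\begin{prop}\label{k2}
For every $k\ge2$ and $(\eta,\psi)\neq0$ we have $\cQ^0_k(\eta,\psi)>0$.
\end{prop}
\begin{proof}
Let $\gamma(r)=(1-r^2/R)_+$. For $k\ge2$ it satisfies
$r\gamma'+k(1-\gamma^2)\ge0$. Expanding $r(\psi_r+k\gamma\psi/r)^2\ge0$ then
gives $r\psi_r^2+k^2\psi^2/r\ge-k(\gamma\psi^2)_r$. We integrate this over
$\cO$. By (G2) and (G4), $\nu<0$ at the points of $\Gamma$ where $\gamma>0$, so
$\cD_k(\psi)\ge k\int_\Gamma\gamma|\nu|\psi^2\dd s$. Together with \eqref{tr}
this implies
\[
\cQ_k^0\ge\frac{\cD_k(\psi)}{10}+\int_\Gamma\Big((k^2+r^2V)\frac{\eta^2}r
-\frac{4k}r\eta\psi+2\beta\psi^2\Big)\dd s,
\qquad\beta:=\frac9{10}k\gamma|\nu|+c .
\]
The integrand is positive definite wherever
\begin{equation}\label{pt}
k^2+r^2V-\frac{2k^2}{r\beta}>0 .
\end{equation}
By \eqref{nu} and (G1), $0<r\nu'\le1+o(1)+r^{-1}(1+\log(r/\alpha))$. Hence there
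is an absolute constant $r_0$ such that $r^2V\ge-\frac52$ and
$2/(r\beta)\le\frac14$ for $r\ge r_0$. This gives \eqref{pt} for $r\ge r_0$.

For $r\le r_0$ put $\ell=\log(r/\alpha)\ge0$. From \eqref{nu}, uniformly in this
range,
\[
r^2V=(1-2\ell^2)e^{-2\ell}+o(1),\qquad r\gamma|\nu|=1+\ell+o(1).
\]
The expression $k^2-20k/(9r\gamma|\nu|)$ increases with $k\ge2$. The left side
of \eqref{pt} is therefore at least
\[
\Big(4-\frac{40}{9(1+\ell)}\Big)+(1-2\ell^2)e^{-2\ell}-o(1).
\]
For $\ell\le\frac15$ the two terms exceed $-0.45$ and $0.61$ respectively. For
$\ell\ge\frac15$ they exceed $0.29$ and $-2e^{-2}>-0.28$. This proves
\eqref{pt}.
\end{proof}

\subsection{Displacement modes}
From now on $\sigma:=R^{-9/5}$.

\begin{prop}\label{k1}
If $(\eta,\psi)\ne0$ and $\eta$ vanishes at the outer equator $(R,0)$, then
$\cQ_1^\sigma(\eta,\psi)>0$.
\end{prop}
\begin{proof}
We may assume that the pair is even or odd, and work in $z\ge0$. Split
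$\Gamma^+$ at $r_1:=\sqrt R$ into $\Gamma_{\rm in}$, where $r\le r_1$, and
$\Gamma_{\rm out}$. Put $\chi=r\psi$ on $\cO$ and $h=\eta/|\nu|$ on
$\Gamma_{\rm in}$. We introduce
\begin{gather*}
G:=\iint_{\cO\cap\{z>0\}}\frac{|\nabla\chi|^2}r\dd r\dd z,\qquad
A:=\int_{\Gamma_{\rm in}}\nu^2h_s^2\,r\dd s,\qquad
Y:=\int_{\Gamma_{\rm out}}\frac{\eta^2}r\dd s,\\
B:=\int_{\Gamma_{\rm in}}|\nu|\Big(\frac{(h-\chi)^2}{r^2}
+\sigma(h^2+\chi^2)\Big)\dd s,\qquad\cN:=G+A+B+Y .
\end{gather*}
Clearly $\cN>0$. We show that $\frac12\cQ_1^\sigma\ge(\frac13-o(1))\cN$.

\medskip\noindent\emph{Step 1: Ground state representation.}
We use \eqref{jac}, factoring $\eta$ by $|\nu|$ on $\Gamma_{\rm in}$ and by $n$
on $\Gamma_{\rm out}$. The boundary term at $r=\alpha$ vanishes because
$\nu_s=0$ there. The one at $r=R$ vanishes because $\eta\in H^1$ is zero there.
The two terms at $r_1$ combine, and we obtain
\[
\tfrac12J_1(\eta)\ge A+Y+2\int_{\Gamma_{\rm in}}\frac{|\nu|h^2}{r^2}\dd s-I_1,
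\qquad I_1:=\frac{r\nu'}{n|\nu|}\,\eta^2\Big|_{r=r_1}.
\]
The identity $r\psi_r^2+\psi^2/r=\chi_r^2/r-(\chi^2/r^2)_r$ gives
\[
\tfrac12\cD_1(\psi)=G-\int_{\Gamma^+}\frac{\nu\chi^2}{r^2}\dd s .
\]
Including the cross term, the undifferentiated terms on $\Gamma_{\rm in}$ sum to
\[
|\nu|\Big(\frac{2(h-\chi)^2}{r^2}+4\sigma h\chi\Big)
=2|\nu|\Big((r^{-2}-\sigma)(h-\chi)^2+\sigma(h^2+\chi^2)\Big).
\]
Since $2\sigma r_1^2\le1$, we conclude that
\begin{equation}\label{rep}
\tfrac12\cQ_1^\sigma\ge2G+A+B+Y-I_1-2I_2-4I_3,
\end{equation}
where
\[
I_2:=\int_{\Gamma^+\cap\{\nu>0\}}\frac{\nu\chi^2}{r^2}\dd s,\qquad
I_3:=\int_{\Gamma_{\rm out}}(r^{-2}+\sigma)|\eta\chi|\dd s .
\]

\medskip\noindent\emph{Step 2: Control at the mouth of the channel.}
By Lemma \ref{torus} the arc $\Gamma^+\cap\{r\le3\}$ is longer than
$\sigma^{-1/2}$. On it $|\nu|\sim r\sim1$, and so
$\sup h^2\lesssim\sigma^{-1/2}\int(h_s^2+\sigma h^2)\dd s$. Let $h_0$ be the
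value of $h$ at $r=3$, and let $\chi_0$ be as in Lemma \ref{trace}. As $B$
controls $h-\chi$ on this arc,
\begin{equation}\label{mouth}
h_0^2+\chi_0^2\lesssim R^{9/10}\cN .
\end{equation}

\medskip\noindent\emph{Step 3: The three remainders.}
By (G4) the coefficient of $\eta^2$ in $I_1$ tends to $1$, and
\[
\nu(r_1)^2\lesssim R^{-1}\log^2R,\qquad
\nu(r_1)^2\int_3^{r_1}\frac{\mathrm dr}{n\nu^2r}\longrightarrow\frac12 .
\]
The Cauchy--Schwarz inequality gives
$\nu(r_1)^2(h(r_1)-h_0)^2\le(\frac12+o(1))A$. With \eqref{mouth},
\begin{equation}\label{I1}
I_1\le\tfrac23A+CR^{-1}(\log R)^2h_0^2\le\tfrac23A+o(1)\cN .
\end{equation}

We split $I_2$ at $r_2:=R^{19/20}$. By $\nu\lesssim r/R$, \eqref{tr} and
\eqref{mouth}, the part with $r\le r_2$ is at most
$CR^{-1/20}G+CR^{-1}(\log R)\chi_0^2=o(1)\cN$. Consider a point
$(r_+,z)\in\Gamma^+$ with $r_+\ge r_2$, and let $(r_-,z)$ be the other end of
its horizontal chord. Since $\nu\ge\kappa r/4$ for $r\ge r_2/2$, this chord lies
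at least $cR^{9/10}$ below the top of $\Gamma$. By Lemma \ref{torus}, it follows
that $(r_-,z)\in\Gamma_{\rm in}$. Along the chord
$(\chi(r_+,z)-\chi(r_-,z))^2\le\frac12r_+^2\int\chi_r^2r^{-1}\dd r$, so that
\[
\frac{\chi(r_+,z)^2}{r_+^2}\le\frac23\int_{r_-}^{r_+}\frac{\chi_r^2}r\dd r
+\frac4{r_2^2}\,\chi(r_-,z)^2 .
\]
We integrate in $z$, using $|\mathrm dz|=|\nu|\dd s$ at both ends and
$r_2^{-2}=o(\sigma)$. This gives
\begin{equation}\label{I2}
I_2\le\tfrac23G+o(1)\cN .
\end{equation}

Lastly $I_3^2\le2Y\int_{\Gamma_{\rm out}}(r^{-3}+\sigma^2r)\chi^2\dd s$. By
\eqref{tr} and \eqref{mouth} this integral is at most
\[
C(R^{-1/2}+\sigma^2R^3)G+C(R^{-1}+\sigma^2R^2)\chi_0^2=o(1)\cN .
\]
Hence $I_3=o(1)\cN$. Inserting this, \eqref{I1} and \eqref{I2} in \eqref{rep}
completes the proof.
\end{proof}

\section{Vortex profiles and linear coercivity}\label{s:prof}
We now fix $\kappa$ so that the results of Section \ref{s:pos} hold.

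\subsection{Construction of the profile}
Near a torus of revolution that is smoothly close to $\Sigma$ we use
coordinates $(s,\rho)$. Here $\rho$ is the signed distance, positive outside,
and $s\in\Gamma$ labels the foot point. We fix $\rho_0>0$ such that these
coordinates are regular, and stay away from the axis, for $|\rho|\le3\rho_0$.
Set $\tau=\rho/\ep$. The next lemma is proved in the Appendix.

\begin{lemma}\label{app}
For small $\ep$ there are an even torus of revolution $\Sigma_\ep$, which is a
normal graph over $\Sigma$ of size $O(\ep)$ in every $C^j$, and a smooth, even,
axisymmetric $\tilde f\ge0$ with
$\|\mathrm E(\tilde f)\|_{C^1}\lesssim\ep^{20}$. In the coordinates of
$\Sigma_\ep$, the function $\tilde f$ vanishes for $\tau\ge\log^2\ep$, and it
equals $1+O(\ep)$ in $C^2$ for $\tau\le-\log^2\ep$. For $|\rho|\le3\rho_0$ the
expansions
\[
\tilde f=q(\tau)+O(\ep),\qquad
\ep\p_\rho\tilde f=q'(\tau)+O(\ep e^{-c|\tau|}+\ep^2)
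\]
hold, and they may be differentiated twice in $s$.
\end{lemma}

Let $\zeta(\rho)$ be a cutoff supported in $|\rho|<\rho_0$ and equal to one for
$|\rho|\le\rho_0/2$. The slow mode is
\begin{equation}\label{phi}
\varphi:=-(\ep/c_0)^{1/2}\zeta\,\p_\rho\tilde f .
\end{equation}
It satisfies $\int\varphi^2\dd\rho=1+O(\ep)$. Every axisymmetric $a$ decomposes
uniquely as
\begin{equation}\label{dec}
a=\eta(s)\varphi+w,\qquad\int w\varphi\dd\rho=0\ \text{ for all }s .
\end{equation}
We measure $\eta$ in $H^1(\Gamma)$, and $w$ in the norm
\[
\|w\|_\ep^2:=\|\nabla w\|^2+\ep^{-2}\|w\|^2+m^2\|w/r\|^2 .
\]

\begin{lemma}\label{slow}
Let $L$ be the operator $L_+$ with $f$ replaced by $\tilde f$. For
$\eta,\hat\eta\in H^1(\Gamma)$ and $w$ as in \eqref{dec},
\begin{align}
|\langle L(\eta\varphi),\hat\eta\varphi\rangle-\langle\cJ\eta,\hat\eta\rangle|
&\lesssim\ep\|\eta\|_{H^1}\|\hat\eta\|_{H^1},\label{ss}\\
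|\langle L(\eta\varphi),w\rangle|&\lesssim\ep^{1/2}\|\eta\|_{H^1}\|w\|_\ep,
\label{sf}\\
\langle Lw,w\rangle&\sim\|w\|_\ep^2 .\label{ff}
\end{align}
\end{lemma}
\begin{proof}
Write $\Delta=\p_\rho^2+H_\rho\p_\rho+\Delta_\rho$, where $H_\rho$ and
$\Delta_\rho$ are the mean curvature and Laplacian of the level sets of $\rho$.
Recall that $\p_\rho H_\rho=-|\mathrm{II}_\rho|^2$, with $\mathrm{II}_\rho$ the
second fundamental form. Differentiating $\mathrm E(\tilde f)$ in $\rho$ and
using Lemma \ref{app} gives
\[
L\varphi=-|\mathrm{II}_\rho|^2\varphi
-4(c_0/\ep)^{1/2}\,\frac{\p_\rho r}{r^3}\,\zeta\tilde f+O(\ep^{3/2}).
\]
In particular $|L\varphi|\lesssim\ep^{-1/2}$. We have $\p_\rho r=\nu+O(\ep)$ and
$\int qq'=-\frac12$. Hence the integral of $\varphi L\varphi$ along a normal
fiber, with its volume factor, is $V+O(\ep)$. Now \eqref{ss} follows from
\[
\langle L(\eta\varphi),\hat\eta\varphi\rangle
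=\langle\varphi\nabla\eta,\varphi\nabla\hat\eta\rangle
+\langle\eta\hat\eta\varphi,L\varphi\rangle .
\]

Next,
\[
\langle L(\eta\varphi),w\rangle=\langle\eta L\varphi,w\rangle
-\langle\nabla\eta\cdot\nabla\varphi,w\rangle
+\langle\varphi\nabla\eta,\nabla w\rangle .
\]
Since $\|w\|\le\ep\|w\|_\ep$, the first term obeys \eqref{sf}. So does the
second, as $\p_s\varphi$ has $L^2$ norm $O(\ep)$ on each fiber. In the third we
freeze the metric and volume factors at $\rho=0$. The error is admissible,
because $\rho\varphi$ also has norm $O(\ep)$ on each fiber. The frozen term is
handled by $\int\varphi\,\p_sw\dd\rho=-\int w\,\p_s\varphi\dd\rho$.

For \eqref{ff}, the operator $\mathcal L:=-\p_\tau^2+W''(q)$ has the simple,
isolated ground state $q'$, with eigenvalue zero. Thus
$\int u\mathcal Lu\ge c\int u^2-C(\int uq')^2$. We localize $w$ to
$|\rho|<\rho_0$ by a fixed partition of unity, multiply by the square root of
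the volume factor, and apply this bound on each fiber. The localization and the
volume factor add bounded potentials. The terms $\kappa m^2$ and
$\ep^{-2}(W''(\tilde f)-W''(q))$ are $O(\ep^{-1})$. By \eqref{dec} the component
along $q'$ has norm $O(\ep)\|w\|$. Away from the interface $W''(\tilde f)\ge c$.
Together these give $\langle Lw,w\rangle\ge c\ep^{-2}\|w\|^2$. Since also
$\langle Lw,w\rangle=\|w\|_\ep^2+O(\ep^{-2})\|w\|^2$, we obtain \eqref{ff}.
\end{proof}

\begin{prop}\label{exist}
For large $m$, equation \eqref{prof} has an even solution $f$ with
$\Phi=e^{im\theta}f\in H^2(\R^3)$ and
$\|f-\tilde f\|_{L^2\cap L^\infty}\lesssim\ep^{16}$. It is positive for $r>0$,
and it decays exponentially, uniformly in $m$. Lemma \ref{slow} holds for
$L_+$, and $L_+$ is invertible on even axisymmetric functions.
\end{prop}
\begin{proof}
In the norm $\|\eta\|_{H^1}+\|w\|_\ep$, the form of $L$ is an $O(\ep^{1/2})$
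perturbation of a block diagonal form. On even functions both blocks are
uniformly invertible, by Proposition \ref{k0} and \eqref{ff}. Hence
$\|L^{-1}h\|\lesssim\|h\|$ for even $h$. Apart from $m^2/r^2$ the potential of
$L$ is $O(\ep^{-2})$, so
$\|e^{im\theta}L^{-1}h\|_{H^2(\R^3)}\lesssim\ep^{-2}\|h\|$. Since
$H^2(\R^3)\subset L^\infty$ and $W''$ is locally Lipschitz, the map
\[
a\mapsto-\ep^{-2}L^{-1}\big(\mathrm E(\tilde f)+W'(\tilde f+a)-W'(\tilde f)
-W''(\tilde f)a\big)
\]
contracts a ball of radius $C\ep^{16}$ in the even functions of
$L^2\cap L^\infty$. Its fixed point gives $f=\tilde f+a$. The operators $L_+$
and $L$ differ by a potential of size $O(\ep^{14})$, which gives the statements
about $L_+$.

There is a constant $K_0$ such that
\begin{equation}\label{vac}
\ep^{-2}(\omega_*-g(|f|))-\kappa m^2\ge c\ep^{-2}\quad\text{for }\rho\ge K_0\ep,
\end{equation}
while $f\ge c$ for $\rho\le K_0\ep$. Testing $L_-f=0$ with the negative part of
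$f$ shows that $f\ge0$. The maximum principle and \eqref{vac} then give strict
positivity and uniform decay.
\end{proof}

\subsection{Coercivity}
For axisymmetric $a,b$ and $k\ge1$ we define
\begin{align*}
Q_k(a,b):={}&\langle L_+a,a\rangle+\langle L_-b,b\rangle
+k^2\big(\|a/r\|^2+\|b/r\|^2\big)\\
&-4km\big\langle(r^{-2}-\sigma_k)a,b\big\rangle ,
\end{align*}
where $\sigma_1=\sigma$ and $\sigma_k=0$ for $k\ge2$. The terms that are
singular on the axis are understood in their combined form, which is
nonnegative:
\begin{equation}\label{ang}
\tfrac12(m-k)^2\|(a+b)/r\|^2+\tfrac12(m+k)^2\|(a-b)/r\|^2 .
\end{equation}

\begin{prop}\label{coer}
For all large $m$ the following hold.
\begin{enumerate}
\item $\langle L_+a,a\rangle\ge c\|a\|^2$ for axisymmetric $a$ orthogonal to $f$
and $zf$.
\item $Q_k(a,b)\ge c(\|a\|^2+\|b\|^2)$ for all $k\ge2$.
\item The same bound holds for $k=1$ if the function $\eta$ in \eqref{dec}
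vanishes at the outer equator.
\end{enumerate}
\end{prop}
\begin{proof}
For (1) we note that
\[
\langle\eta\varphi,f\rangle=\tfrac12(\ep/c_0)^{1/2}
\big(\langle\eta,1\rangle+O(\ep)\|\eta\|\big),\qquad
|\langle w,f\rangle|\lesssim\ep\|w\|_\ep,
\]
and similarly for $zf$. The constraints thus imply that $\langle\eta,1\rangle$
and $\langle\eta,z\rangle$ are $O(\ep^{1/2})(\|\eta\|+\|w\|_\ep)$. Proposition
\ref{k0} and compactness give
$J_0(\eta)\ge c\|\eta\|_{H^1}^2-C\langle\eta,1\rangle^2-C\langle\eta,z\rangle^2$,
and (1) follows from Lemma \ref{slow}. We prove (2) and (3) together.

\medskip\noindent\emph{Step 1: Localization.}
Choose $\zeta_1^2+\zeta_2^2=1$, with $\zeta_1=1$ for $\rho\le\rho_0$ and
$\zeta_1=0$ for $\rho\ge2\rho_0$. By \eqref{ang} and the smallness of $f$ on the
support of $\zeta_2$,
\[
Q_k(\zeta_2a,\zeta_2b)\ge c\ep^{-2}(\|\zeta_2a\|^2+\|\zeta_2b\|^2).
\]
The localization error is a bounded potential supported in $\rho\ge\rho_0$, and
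multiplication by $\zeta_1$ does not change $\eta$. It therefore suffices to
prove the bounds for pairs supported in $\rho\le2\rho_0$, with $Q_k$ replaced by
\[
\hat Q_k(a,b):=Q_k(a,b)-C\|(a,b)\|^2_{L^2(\rho>\rho_0)} .
\]
For such a pair put $b=\sqrt2f\psi$. Then
$\langle L_-b,b\rangle=2\|f\nabla\psi\|^2$, because $L_-f=0$. The quantity
\[
M^2:=\|\eta_s\|^2+k^2\|\eta\|^2+\|w\|_\ep^2+k^2\|w\|^2+\|f\nabla\psi\|^2
+k^2\|f\psi\|^2
\]
dominates $\|a\|^2+\|b\|^2$. If the proposition fails, there is a sequence with
$m\to\infty$, wave numbers $k=k(m)$, $M=1$, and $\limsup\hat Q_k\le0$.

\medskip\noindent\emph{Step 2: Compactness.}
Inside $\Sigma_\ep$ we have $f\ge c$. We identify this region with $D$ by
diffeomorphisms that tend smoothly to the identity. Along a subsequence,
$\psi\rightharpoonup\psi_\infty$ in $H^1(\cO)$, with strong convergence of the
traces in $L^2(\Gamma)$. Likewise $\eta\to\eta_\infty$ uniformly and weakly in
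$H^1(\Gamma)$. The norms $\|\psi(\cdot,\rho)\|_{L^2(\Gamma)}$ are bounded for
$-\rho_0\le\rho\le0$. For each fixed $K$ the function $f$ is bounded below on
$|\rho|\le K\ep$, and so
\begin{equation}\label{layer}
\sup_{|\rho|\le K\ep}\|\psi(\cdot,\rho)-\psi_\infty\|_{L^2(\Gamma)}\to0 .
\end{equation}
Let $\xi$ be a cutoff that rises from $0$ to $1$ on $K_0\le\tau\le K_0+1$. By
\eqref{vac} and \eqref{layer},
\[
c\ep^{-2}\|\xi b\|^2\le\langle L_-(\xi b),\xi b\rangle
=2\|f\nabla(\xi\psi)\|^2\lesssim\ep^{-1}.
\]
Using \eqref{layer} once more for $0\le\tau\le K_0+1$, we get
\begin{equation}\label{out}
\|b\|_{L^2(\rho>0)}\lesssim\ep^{1/2}.
\end{equation}
As $a=w$ for $\rho>\rho_0$, it follows that $\hat Q_k=Q_k+o(1)$.

\medskip\noindent\emph{Step 3: The coupling term.}
The contribution of $w$ to the last term of $Q_k$ is at most
$Cm\|w\|\,k\|b\|\lesssim m\ep\to0$. By \eqref{scale} and \eqref{phi} we have
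$m\varphi=-\sqrt2\,\zeta\p_\rho\tilde f$. We claim that
\[
\int m\varphi\,b\dd\rho\to\psi_\infty\quad\text{in }L^2(\Gamma).
\]
Indeed, by \eqref{layer} the part $|\tau|\le K$ tends to
$-2\psi_\infty\int_{-K}^Kqq'$. The part $\tau<-K$ is $O(e^{-cK}+\ep)$ by the
bound on the traces. The part $\tau>K$ is $O(e^{-cK}+\ep)$ by \eqref{out} and
the Cauchy--Schwarz inequality. Letting $K\to\infty$ proves the claim. The
argument is unchanged by a smooth weight, and $k\|\eta\|\le1$. Hence
\[
4km\big\langle(r^{-2}-\sigma_k)a,b\big\rangle
=4k\int_\Gamma(r^{-2}-\sigma_k)\eta\psi_\infty\,r\dd s+o(1).
\]

\medskip\noindent\emph{Step 4: Passage to the limit.}
By \eqref{dec}, $k^2\|a/r\|^2=k^2\|\eta/r\|^2+k^2\|w/r\|^2+O(\ep)$. Together with
Lemma \ref{slow} this gives
\begin{equation}\label{low}
\begin{aligned}
\hat Q_k\ge{}&J_k(\eta)+c\|w\|_\ep^2+k^2\|w/r\|^2+2\|f\nabla\psi\|^2
+2k^2\|f\psi/r\|^2\\
&-4k\int_\Gamma(r^{-2}-\sigma_k)\eta\psi_\infty\,r\dd s-o(1).
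\end{aligned}
\end{equation}
Since $M=1$, the right side is at least
$c-C\|\eta\|^2-C\|\psi_\infty\|_{L^2(\Gamma)}-o(1)$. Thus
$(\eta_\infty,\psi_\infty)\ne0$. As $k\|\eta\|$ and $k\|f\psi\|$ are at most one,
the wave numbers are bounded, and we may take $k$ constant. Now $f\to1$ locally
uniformly in $\cO$, so lower semicontinuity in \eqref{low} yields
$\cQ_k^{\sigma_k}(\eta_\infty,\psi_\infty)\le0$. If $k=1$, then $\eta_\infty$
vanishes at the outer equator. This contradicts Proposition \ref{k2} or
Proposition \ref{k1}.
\end{proof}

\section{Linear and orbital stability}\label{s:stab}
In terms of $v=e^{im\theta}(a+ib)$, the flow \eqref{lin} is the free
Schr\"odinger flow plus real-linear terms with $W^{1,\infty}$ coefficients. It
therefore defines a group $S(t)$ on $H^1(\R^3)$, viewed as a real space. Let
$f_1:=L_+^{-1}f$ be the even function given by Proposition \ref{exist}, and set
\[
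\mathcal Z:=\operatorname{span}_\R\big\{i\Phi,\ e^{im\theta}f_1,\ \p_j\Phi,\
ix_j\Phi\ :\ j=1,2,3\big\}.
\]
These modes change the phase, frequency, position and velocity of the soliton.
The generator annihilates $i\Phi$ and $\p_j\Phi$. It sends $e^{im\theta}f_1$ to
$-i\Phi$, and $ix_j\Phi$ to $-2\p_j\Phi$. Thus $\mathcal Z$ is invariant, and
$S(t)$ grows linearly on it.

\begin{thm}\label{main}
There is an absolute constant $\kappa_0>0$ with the following property. Let $g$
satisfy \eqref{W}, with $f_*=1$, and let $\kappa\in(0,\kappa_0)$. Then there is
an $m_0$ such that, for every integer $m\ge m_0$, equation \eqref{NLS} has a
vortex torus
\[
\Psi=e^{i\omega t+im\theta}f(\ep r,\ep z),\qquad\ep=\frac{2c_0}{m^2},\qquad
\omega=\omega_*-\frac{4c_0^2\kappa}{m^2},
\]
which is linearly stable. More precisely, there is an invariant splitting
$H^1(\R^3)=\mathcal Z\oplus\mathcal Y$, with $\mathcal Y$ closed, such that
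\[
\sup_{t\in\R}\|S(t)v\|_{H^1}\le C_m\|v\|_{H^1}\qquad\text{for all }
v\in\mathcal Y .
\]
In particular $\|S(t)\|\le C_m(1+|t|)$, and the spectrum of the linearization
lies on the imaginary axis. As $m\to\infty$ the profile $f$ converges in $L^2$ to
the characteristic function of $D$, so the mass of $\Psi$ is
$(|D|+o(1))(2c_0)^{-3}m^6$.
\end{thm}
\begin{proof}
Existence and convergence follow from Lemma \ref{app} and Proposition
\ref{exist}. We fix a large $m$; constants may now depend on it. The flow
conserves
\[
\mathcal E(v):=\int_{\R^3}\big(aL_+a+bL_-b+4mr^{-2}a\,\p_\theta b\big)\dd x .
\]
It preserves the axisymmetric pairs $(a,b)$, and for each $k\ge1$ the sector
\[
a=a_1\cos k\theta+a_2\sin k\theta,\qquad b=-b_1\sin k\theta+b_2\cos k\theta .
\]
By \eqref{lin}, $\mathcal M(v):=\int a\,\p_\theta b\dd x$ is conserved in each
sector. Let $\Pi_1$ be the projection onto the sector $k=1$. The form
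\[
\mathcal H(v):=\mathcal E(v)-4m\sigma\mathcal M(\Pi_1v)
\]
is then conserved and bounded on $H^1$, and
$\mathcal H(v)\ge\|\nabla v\|_{L^2}^2-C\|v\|_{L^2}^2$. The sectors are orthogonal
for $\mathcal H$. In the sector $k\ge1$ it equals
$\pi Q_k(a_1,b_1)+\pi Q_k(a_2,b_2)$. It suffices to find a closed invariant
complement $\mathcal Y$ of $\mathcal Z$ on which
$\mathcal H(v)\ge c\|v\|_{L^2}^2$, for $\mathcal H$ is then equivalent to the
squared $H^1$ norm on $\mathcal Y$. We define $\mathcal Y$ sector by sector.

\medskip\noindent\emph{Step 1: The sectors $k\ge2$.}
These are placed in $\mathcal Y$ entirely. Proposition \ref{coer}(2) gives the
bound, uniformly in $k$.

\medskip\noindent\emph{Step 2: The sector $k=0$.}
We have $\langle f_1,f\rangle\ne0$. Otherwise $f_1$ would be orthogonal to $f$
and $zf$ while $\langle L_+f_1,f_1\rangle=0$, contrary to Proposition
\ref{coer}(1). Also $\langle\p_zf,zf\rangle=-\frac12\|f\|^2$. The conditions
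\[
a\perp f,\ zf,\qquad b\perp f_1,\ \p_zf
\]
therefore define a complement of $\mathcal Z$ in this sector. It is invariant,
because $L_-f=L_+\p_zf=0$, $L_+f_1=f$ and $L_-(zf)=-2\p_zf$. The operator $L_-$
has the positive ground state $f$, and its essential spectrum starts at
$\omega/\ep^2>0$. So it is coercive on the functions orthogonal to $f_1$. The
operator $L_+$ is covered by Proposition \ref{coer}(1).

\medskip\noindent\emph{Step 3: The sector $k=1$.}
In this sector $\mathcal Z$ consists of the $v$ for which both $(a_1,b_1)$ and
$(a_2,b_2)$ lie in the plane spanned by
\[
\mathbf t=(\p_rf,\ mf/r),\qquad\mathbf b=(0,\ rf).
\]
Translations lie in the kernel of $\mathcal E$. For the bilinear form of $Q_1$
we therefore have
\begin{align*}
Q_1[\mathbf t,\mathbf t]&=4m^2\sigma\iint f\,\p_rf\dd r\dd z=0,\\
Q_1[\mathbf t,\mathbf b]&=2m\sigma\langle\p_rf,rf\rangle=-2m\sigma\|f\|^2\ne0 .
\end{align*}
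Thus $Q_1$ is nondegenerate on this plane, and the plane contains a vector
$\mathbf e$ with $Q_1(\mathbf e)=-1$. We take the $\mathcal H$-orthogonal
complement of $\mathcal Z$ in the sector. It is invariant because $\mathcal H$ is
conserved and $\mathcal Z$ is invariant.

Let $\mathbf u$ be $Q_1$-orthogonal to $\mathbf t$ and $\mathbf b$. As
$Q_1(\mathbf e)<0$, the vector $\mathbf e$ violates the single linear condition
of Proposition \ref{coer}(3). Hence $\mathbf u-\lambda\mathbf e$ satisfies that
condition for some $\lambda\in\R$, and
\[
Q_1(\mathbf u)=\lambda^2+Q_1(\mathbf u-\lambda\mathbf e)
\ge\lambda^2+c\|\mathbf u-\lambda\mathbf e\|^2\ge c'\|\mathbf u\|^2 .
\]
This completes the proof.
\end{proof}

The rotating frame was needed only for $k=1$. If a symmetry excludes that
sector, the energy controls the nonlinear flow as well. For an integer $N\ge2$
let $X_N$ be the space of $\Psi\in H^1(\R^3)$ with
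$\Psi(r,\theta+2\pi/N,z)=e^{2\pi im/N}\Psi(r,\theta,z)$.

\begin{cor}\label{orb}
For the cubic--quintic equation, each vortex torus of Theorem \ref{main} is
orbitally stable in $X_N$ for every $N\ge2$. That is, given $\mu>0$, every
solution that starts in $X_N$ sufficiently close to it stays, for all time,
within $H^1$ distance $\mu$ of its orbit under phase rotations and translations
in $z$.
\end{cor}
\begin{proof}
The equation is globally well posed in $H^1(\R^3)$, with conservation of mass
and energy \cite{Z}, and it preserves $X_N$. In the variables \eqref{scale} the
conserved action
\[
\mathcal S(U):=\int_{\R^3}\big(|\nabla U|^2+2\ep^{-2}W(|U|)
-\kappa m^2|U|^2\big)\dd x
\]
satisfies
$\mathcal S(\Phi+v)=\mathcal S(\Phi)+\mathcal E(v)+o(\|v\|_{H^1}^2)$. Near the
orbit we can choose the phase and the $z$-translation so that $a\perp zf$ and
$b\perp f_1$. This follows from the implicit function theorem, since
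$\langle\p_zf,zf\rangle$ and $\langle f,f_1\rangle$ are nonzero. Elements of
$X_N$ contain only wave numbers divisible by $N$. By Steps 1 and 2 above,
$\mathcal E(v)+K(\int af\dd x)^2\ge c\|v\|_{H^1}^2$ for some $K$. The conserved
functional
\[
\mathcal S(U)-\mathcal S(\Phi)+K\big(\|U\|_{L^2}^2-\|\Phi\|_{L^2}^2\big)^2
\]
is therefore comparable, near the orbit, to the squared distance from the
orbit. The result follows by continuity in time.
\end{proof}

\section{Appendix}
\subsection{Weighted trace inequalities}
\begin{proof}[Proof of Lemma \ref{trace}]
Choose points $p_j$ along $\Gamma$, with radii $r_j$, so that the arc from $p_j$
to $p_{j+1}$ has length $r_j/8$, except possibly the last. Let $B_j$ be the
intersection of $\cO$ with the disc of radius $r_j/2$ about $p_j$. On $B_j$ we
have $r\sim r_j$. The length of a convex curve inside a disc is at most the
perimeter of the disc, so the $B_j$ have bounded overlap. The diameter and
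inradius of $\cO$ are comparable. Shrinking an inscribed disc toward $p_j$
therefore shows that $B_j\cap B_{j+1}$ contains a disc of radius $cr_j$. The
Poincar\'e and trace inequalities thus hold on the convex sets $B_j$ with
uniform scaled constants. If $\bar\chi_j$ is the mean of $\chi$ on $B_j$, then
\[
r_j^{-1}\int_{\Gamma\cap\p B_j}(\chi-\bar\chi_j)^2\dd s
+(\bar\chi_{j+1}-\bar\chi_j)^2\lesssim
e_j:=\iint_{B_j\cup B_{j+1}}|\nabla\chi|^2\dd r\dd z .
\]
In the same way
$\int_{\Gamma\cap\p B_j}\psi^2\dd s\lesssim
\iint_{B_j}(r_j|\nabla\psi|^2+r_j^{-1}\psi^2)\dd r\dd z$. Summation gives the
first inequality in \eqref{tr}.

For the second, place $p_1$ at $r=2$ and follow $\Gamma^+$ to the outer equator.
By (G3) the radii grow geometrically until they reach $R/2$, and only a bounded
number of points remain after that. So $r_j\gtrsim\lambda^{j-i}r_i$ for $j\ge i$,
with an absolute $\lambda>1$. Young's inequality for sequences gives
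\[
\sum_jr_j^{-1}(\bar\chi_j-\bar\chi_1)^2\lesssim\sum_jr_j^{-1}e_j
\lesssim\iint_\cO\frac{|\nabla\chi|^2}r\dd r\dd z .
\]
This proves the second inequality with $\bar\chi_1$ in place of $\chi_0$.
Restricting it to $2\le r\le3$ bounds $(\chi_0-\bar\chi_1)^2$ by the same
quantity.
\end{proof}

\subsection{The approximate profile}
\begin{proof}[Proof of Lemma \ref{app}]
Since $W'(1)=0$ and $W''(1)>0$, we can solve recursively for
$\Theta=1+\sum_{j=1}^{21}\ep^j\Theta_j(r)$ such that
$\mathrm E(\Theta)=O(\ep^{22})$ smoothly on compact subsets of $r>0$. The first
coefficient is $\Theta_1=-2c_0(r^{-2}-\kappa)/W''(1)$. For any $u\ge0$,
\begin{equation}\label{fac}
\frac{\mathrm E(\Theta u)-u\,\mathrm E(\Theta)}\Theta
=-\ep^2\Delta u-2\ep^2\nabla\log\Theta\cdot\nabla u+\mathcal G(\Theta,u),
\end{equation}
where $\mathcal G(\Theta,u):=(W'(\Theta u)-uW'(\Theta))/\Theta$. The function
$\mathcal G$ vanishes at $u=0$ and $u=1$, and $\mathcal G(1,u)=W'(u)$.

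Let $\Sigma'$ be an even torus of revolution near $\Sigma$. In its coordinates
we insert $u=q(\tau)+\sum_{j=1}^{21}\ep^ju_j(s,\tau)$ into \eqref{fac} and expand
in $\ep$. The coefficient of $\ep^j$ has the form $\mathcal Lu_j-R_j$, where
$R_j$ depends only on the earlier terms. Call a function \emph{localized} if it
and each of its derivatives are bounded by $|q'|$ times a polynomial in
$|\tau|$. If the earlier terms are localized then so is $R_j$, by the vanishing
of $\mathcal G$ at $u=0,1$. Put $\Lambda_j:=c_0^{-1}\int R_jq'\dd\tau$. Variation
of constants gives a unique localized $u_j\perp q'$ with
$\mathcal Lu_j=R_j-\Lambda_jq'$. With these choices the right side of
\eqref{fac} equals $-q'\sum_{j=1}^{21}\ep^j\Lambda_j+O(\ep^{22})$ for
$|\tau|\le\log^2\ep$, and one derivative costs at most a factor $\ep^{-1}$.

At first order
\[
R_1=Hq'-\Theta_1\big(qW''(q)-W'(q)-qW''(1)\big).
\]
Since $\int(qW''(q)-W'(q))q'=0$ and $\int qq'=-\frac12$, we find
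$\Lambda_1=H+r^{-2}-\kappa$. Each $\Lambda_j$ is a smooth function of $s$ and of
finitely many derivatives of the graph function of $\Sigma'$, and it is even.
At $\Sigma$ the function $\Lambda_1$ vanishes and has linearization $\cJ$, which
is invertible on even functions by Proposition \ref{k0}. We can therefore
choose even $h_1,\dots,h_{20}$ successively so that
$\sum\ep^j\Lambda_j=O(\ep^{22})$ on the graph $\Sigma_\ep$ of $\sum\ep^jh_j$.

Finally we cut $u$ off to $1$ on the inside and to $0$ on the outside, in the
range $\frac12\log^2\ep\le|\tau|\le\log^2\ep$. The error is smaller than every
power of $\ep$. For $|\tau|\le\log^2\ep$ we have $u=(1+o(1))q>0$ before the
cutoff, so only the values of $W$ on $[0,\infty)$ are used. The function
$\tilde f:=\Theta u$ has the stated properties.
\end{proof}

\end{document}
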